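\documentclass{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem*{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rad}{\mathrm{Rad}}
\newcommand{\eps}{\epsilon}

\title{On the Number of Elliptic Curves with Restricted Conductor Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number of twist-minimal elliptic curves over $\Q$ with height about $X$ and conductor at most $N$ is $O(NX^{-1/6+\eps}+X^{5/12+\eps})$. This is sharp up to $X^\eps$ when $X^{7/12}\le N\le X$. It determines the exponent in the distribution of the Szpiro ratio up to $12/7$, and is the analogue for elliptic curves of Kane's theorem on Mazur's counting version of the abc-conjecture. We deduce that the conjectured asymptotic formula $cN^{5/6}$ for elliptic curves ordered by conductor holds for the family of all curves whose height is at most the $\kappa$-th power of their conductor, for any $1<\kappa<2$, and that this family has bounded average rank. The formula was known for $\kappa<7/4$, under further restrictions at $2$, $3$ and $\infty$.
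\end{abstract}

\section{Introduction}

The abc-conjecture can be phrased as a statement about elliptic curves. Let $E$ be an elliptic curve over $\Q$ with conductor $N_E$. The invariants of a minimal model satisfy
$$c_4^3-c_6^2=1728\Delta,$$
and the height of $E$ is $H(E)=\max(|c_4|^3,c_6^2)$. If $c_4$ and $\Delta$ are relatively prime, then $E$ is semistable and $N_E$ is the radical $\rad(\Delta)$. The following is equivalent to the abc-conjecture (see \cite[Chapter 12]{BG}).

\begin{conj}\label{szpiro} {\em (Generalized Szpiro Conjecture)}
For every $\eps>0$ we have $H(E)=O(N_E^{6+\eps})$.
\end{conj}

Behind such a statement lies a counting problem. Mazur \cite{mazur} predicted that for $a+b+c>1$ there are $M^{a+b+c-1+o(1)}$ coprime triples of size $M$ with sum zero and radicals at most $M^a,M^b,M^c$. Kane \cite{kane} proved the upper bound $O(M^{a+b+c-1+\eps}+M^{1+\eps})$, whose second term is about the square root of the number of all triples. For smaller radicals see \cite{BBLT}. These triples correspond to Frey curves, which form a thin family. We consider the same question for elliptic curves in general.

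Call $E$ \emph{twist-minimal} if no quadratic twist of $E$ has smaller $|\Delta|$. Every semistable curve is twist-minimal, and every curve is a twist of a twist-minimal one. There are about $X^{5/6}$ curves of height $X$, and $X^{\nu+o(1)}$ integers up to $X$ have radical at most $X^\nu$. Mazur's reasoning therefore suggests the following.

\begin{conj}\label{mainConj}
Let $S(X,N)$ be the number of twist-minimal curves with $X/2<H(E)\le X$ and $N_E\le N$. For fixed $1/6<\nu\le1$,
$$S(X,X^\nu)=X^{\nu-1/6+o(1)}.$$
\end{conj}

Upper bounds of this kind are the obstacle to ordering curves by conductor. Building on Brumer and McGuinness \cite{BM}, Watkins \cite{watkins} conjectured that the number of curves with $N_E\le N$ is asymptotic to $cN^{5/6}$, where $c$ is a product of local densities. Duke and Kowalski \cite{DK} proved the bound $O(N^{1+\eps})$. Fouvry, Nair and Tenenbaum \cite{FNT} showed that the Szpiro ratio $\log|\Delta|/\log N_E$ is close to $1$ for almost all curves, and Cowan \cite{cowan} found the distribution of $N_E/H(E)$. The closest work to ours is that of Shankar, Shankar and Wang \cite{SSW}. They proved the expected asymptotic formula for curves with $|\Delta|<N_E^\kappa$, where $\kappa<7/4$, which have good reduction at $2$ and $3$ and $j$-invariant at most $\log|\Delta|$. The last condition removes the curves whose discriminant is much smaller than their height. See also the recent preprints \cite{CK}, on the ordering by discriminant, and \cite{cond}, on the ordering by conductor, which we understand to be conditional. We use neither.

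The lower bound in Conjecture \ref{mainConj} is easy in the range that concerns us.

\begin{thm}\label{lowerThm}
For fixed $1/2<\nu\le1$ there are $\Omega(X^{\nu-1/6})$ semistable curves with $X/2<H(E)\le X$, $|\Delta|\gg X$ and $N_E\le X^\nu$.
\end{thm}

Our main result is an upper bound whose second term is again the square root of the size of the whole family. Throughout, an estimate containing $\eps$ holds for every $\eps>0$, with an implied constant depending on $\eps$.

\begin{thm}\label{upperThm}
For all $X,N\ge1$ we have $S(X,N)=O(NX^{-1/6+\eps}+X^{5/12+\eps})$.
\end{thm}

Thus Conjecture \ref{mainConj} holds for $\nu\ge7/12$. Summing over dyadic ranges of the height gives the following.

\begin{cor}
For fixed $1\le\sigma\le12/7$, the number of twist-minimal curves of height at most $X$ and Szpiro ratio at least $\sigma$ is $X^{1/\sigma-1/6+o(1)}$.
\end{cor}

Since $X^{5/12}<N^{5/6}$ when $X<N^2$, we can also count by conductor. Let $\sigma_p(j)$ be the Haar measure of the set of Weierstrass equations over $\Z_p$ which are minimal and have $v_p(\Delta/N_E)=j$. Put
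$$c=\frac{\mathrm{Area}\{(A,B)\in\R^2:|A^3-B^2|\le1728\}}{3456}\ \prod_p\sum_{j\ge0}\sigma_p(j)p^{5j/6}.$$

\begin{thm}\label{condThm}
Fix $1<\kappa<2$. The number of elliptic curves over $\Q$ with $N_E\le N$ and $H(E)\le N_E^\kappa$ is asymptotic to $cN^{5/6}$. The average rank of these curves is bounded as $N\to\infty$.
\end{thm}

Here there is no condition on twists, on reduction types or on the $j$-invariant.

Following the plan of \cite{kane}, we sort curves by the shape of $\Delta$ and prove bounds suited to different shapes. If many primes divide $\Delta$ exactly twice, then $E$ arises from a value of a binary cubic form of small discriminant. If many divide it exactly three times, then $E$ arises from a quartic form with $I=0$ and $J$ small. Both descents are due to Mordell \cite{mordell}. We count the quartic forms by writing them as Jacobians of pencils of cubics. For the remaining shapes we apply Poisson summation to a lattice of cubics, and count the dual vectors by treating them as cubic forms in their own right. Cubic rings and Poisson summation also appear in \cite{SSW}, and localizing along the cuspidal cubic is an idea of Elkies \cite{elkies}. The count of quartic forms and the count of dual vectors are the main new steps.

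Section \ref{latticeSec} contains the proof of Theorem \ref{lowerThm} and the two bounds that come from cubic forms. Section \ref{quarticSec} treats quartic forms and completes the proof of Theorem \ref{upperThm}. Theorem \ref{condThm} is deduced in Section \ref{condSec}.

\section{Lattice Methods}\label{latticeSec}

\subsection{Lattice Lower Bounds}

As in \cite{kane}, it suffices to force divisibility by a large power of a small prime.

\begin{proof}[Proof of Theorem \ref{lowerThm}]
For $b\equiv1\pmod4$, the curve $y^2+y=x^3+ax+(b-1)/4$ has $c_4=-48a$, $c_6=-216b$ and $\Delta=-64a^3-27b^2$. This equation is minimal and semistable if $\gcd(a,3b)=1$. Let $q$ be the power of $5$ in $(X^{1-\nu},5X^{1-\nu}]$. Take $a\equiv2\pmod{15}$ with $X/2<(48a)^3\le X$. By Hensel's lemma, $q\mid\Delta$ for all $b$ in some class modulo $q$. The number of such $b\equiv1\pmod 4$ which are prime to $a$ and satisfy $0<216b\le\sqrt{X/2}$ is
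$$\Omega\left(\frac{\varphi(a)}{a}X^{\nu-1/2}\right)-O(X^\eps).$$
Each gives $|\Delta|\gg X$ and $N_E\le5|\Delta|/q\le X^\nu$. Now sum over $a$.
\end{proof}

\subsection{Dyadic Intervals}\label{dyadicSec}

Until Section \ref{condSec}, $E$ is twist-minimal with $X/2<H(E)\le X$, and $A=c_4$, $B=c_6$. A multiplicative prime divides neither $A$ nor $B$. An additive prime is potentially good, since otherwise a twist would lower $|\Delta|$. Hence $v_p(\Delta)$ is bounded at additive primes, including $2$ and $3$. For additive $p\ge5$ we cannot have both $p^2\mid A$ and $p^3\mid B$, so there are three cases:
$$
\begin{array}{c|ccc}
\text{type}&v_p(A)&v_p(B)&v_p(\Delta)\\ \hline
\mathrm{II}&\ge1&1&2\\
\mathrm{III}&1&\ge2&3\\
\mathrm{IV}&\ge2&2&4
\end{array}
$$

We write
$$|\Delta|=xy^2z^3k,\qquad r=\rad(k),$$
as follows. A multiplicative prime with $v_p(\Delta)=1$, $2$ or $3$ contributes $p$ to $x$, $y$ or $z$ respectively. One with $v_p(\Delta)\ge4$ contributes its full power to $k$. A prime of type II contributes $p^2$ to $x$, one of type III contributes $p$ to each of $x$ and $y$, and one of type IV contributes $p$ to each of $x$ and $z$. If $2$ or $3$ is additive, its bounded power goes into $x$. Then $N_E\asymp xyzr$.

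We factor $k$ in two ways,
$$k=k_1^3\ell^2=j_1j_2^2j_3^3,$$
with $k_1$ and $j_1j_2$ squarefree. Put $e=zk_1$ and $m_0=e\ell$. Then $e$ is squarefree and $|\Delta|=xe(ym_0)^2$. Since every exponent in $k$ is at least $4$, one checks prime by prime that
\begin{equation}\label{kIneq}
r^2k_1^2\ell\le k,\qquad r\le k_1\sqrt{\ell},\qquad r^3j_2^2\le k .
\end{equation}

\begin{defn}
A \emph{box} is the set of curves as above for which each of the numbers $x,y,z,k,r,k_1,j_1,j_2$ lies in a given interval $[2^n,2^{n+1})$.
\end{defn}

There are $O(X^\eps)$ boxes, so we work in one of them. In estimates, each letter may also denote the left end of its interval. With this convention we set
$$N=xyzr,\qquad T=\frac{X}{xy^2z^3k}\ge1 .$$
We use freely the divisor bound, and the fact that $O(X^\eps)$ integers of size $X^{O(1)}$ have any given radical (proved, for example, in \cite{kane}).

Let $\psi(\zeta)=\zeta^3-3A\zeta+2B$. This has a rational root exactly when $E$ has a rational point of order $2$. Choose an integer $b$ of size $X^{O(1)}$ with $Ab\equiv B\pmod{p^{v_p(\Delta)}}$ at every multiplicative prime, and $p^2\mid b$ at every additive $p\ge5$. At a multiplicative prime, $p^{v_p(\Delta)}$ then divides each of
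\begin{equation}\label{bDiv}
b^2-A,\qquad \psi(b),\qquad b^4-6Ab^2+8Bb-3A^2 .
\end{equation}

\subsection{Lattice Upper Bounds}

We begin with a variant of the primitive vector lemma of \cite{kane}.

\begin{lem}\label{starLem}
Let $\Gamma\subset\R^2$ be a lattice of covolume $q$ whose nonzero vectors have length at least $X^{-O(1)}$. Let $\Omega$ be a semialgebraic set of bounded complexity, star-shaped about $0$ and contained in a disc of radius $X^{O(1)}$. The nonzero points of $\Gamma\cap\Omega$ lie on $O(\log X+\mathrm{Area}(\Omega)/q)$ rays.
\end{lem}
\begin{proof}
For each of $O(\log X)$ dyadic values of $R$, the directions in which $\Omega$ has radius in $[R,2R)$ form $O(1)$ arcs, which we may take to have angle $\phi\le1$. Lattice points on consecutive rays in such an arc span non-overlapping triangles of area at least $q/2$. So the arc contains $1+O(R^2\phi/q)$ of our rays, and it contributes at least $R^2\phi/2$ to the area of $\Omega$.
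\end{proof}

For $n=3$ or $4$, we write $F=(F_0,\dots,F_n)$ for the form $\sum\binom ni F_is^{n-i}t^i$, and call it integral if the $F_i$ are integers. A \emph{class} is an $\mathrm{SL}_2(\Z)$-orbit of integral forms. Let $Q$ and $G$ be the covariants with leading coefficients
$$F_1^2-F_0F_2\qquad\text{and}\qquad F_0^2F_3-3F_0F_1F_2+2F_1^3 .$$
For a cubic, $Q=(F_1^2-F_0F_2)s^2+(F_1F_2-F_0F_3)st+(F_2^2-F_1F_3)t^2$, and we let $\delta$ be the discriminant of $Q$. A quartic has the invariants
\begin{align*}
I&=F_0F_4-4F_1F_3+3F_2^2,\\
J&=F_0F_2F_4+2F_1F_2F_3-F_0F_3^2-F_1^2F_4-F_2^3 .
\end{align*}
All our quartics have $I=0$. The classical syzygies then read
\begin{equation}\label{syz}
G^2-4Q^3=DF^{n-1},
\end{equation}
where $D=\delta$ if $n=3$ and $D=-J$ if $n=4$.

If $D\ne0$, a real matrix of determinant $\pm1$ carries $F$ to $\lambda F^0$, where $F^0$ is one of finitely many fixed forms with distinct roots. Here $\lambda\asymp|\delta|^{1/4}$ or $\lambda\asymp|J|^{1/3}$. All forms that we meet, including our class representatives, have coefficients $X^{O(1)}$. Their roots are therefore $X^{-O(1)}$ apart, so these real matrices, and the matrices relating equivalent forms, have entries $X^{O(1)}$. This provides the size conditions whenever we use Lemma \ref{starLem}.

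\begin{lem}\label{pointLem}
Let $F$ be integral with $D\ne0$, let $q\le X$, and put $M=(X/(T|D|))^{1/(n-1)}$. Consider the primitive $u\in\Z^2$ such that
\begin{itemize}
\item $(Q(u),G(u))=(A,2B)$ for a curve in the box, and $q\mid F(u)$;
\item each prime $p\mid q$ either does not divide $Q(u)$, or satisfies $p\ge5$, $p\,\|\,q$ and $F\not\equiv0\pmod p$.
\end{itemize}
Their number is $O(X^\eps(1+MX^{-1/6}/q))$.
\end{lem}
\begin{proof}
Suppose that $p\mid F(u)$ and $p\nmid Q(u)$. Moving $u$ to $(1,0)$ makes $F_1$ a unit, so the derivative $nF_1$ has valuation $v_p(n)$. By Hensel's lemma there are $O(1)$ such points in $\mathbb P^1(\Z/p^{v_p(q)})$. The same is clear for the second kind of prime. So $u$ lies in one of $O(X^\eps)$ lattices of index $q$.

Let $H_u=\max(|Q(u)|^3,G(u)^2/4)$. By (\ref{syz}), $u$ lies in the star-shaped region where $H_u\le X$ and $|DF(u)^{n-1}|\ll H_u/T$. Pass to the coordinates in which $F=\lambda F^0$. The second condition confines $u$ to angles $O(T^{-1/(n-1)})$ about the real roots. The first gives $|u|^2\ll X^{1/3}|D|^{-1/2}$ if $n=3$, and $|u|^2\ll X^{1/6}|D|^{-1/3}$ if $n=4$. In both cases the area is $O(MX^{-1/6})$, and Lemma \ref{starLem} applies.
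\end{proof}

Next we count classes of cubics. Let $s(d)$ be the largest integer whose square divides $d$. Let $\Theta(d)$ be $s(d)$ times the size of the $3$-torsion of the class group of $\Q(\sqrt d)$. Davenport and Heilbronn \cite{DH} proved that this $3$-torsion has bounded average over quadratic fields. Summing over the values of $s(d)$ gives
\begin{equation}\label{DHeq}
\sum_{0<|d|\le Z}\Theta(d)\ll Z^{1+\eps}.
\end{equation}
The next proof uses the correspondence between cubic forms and cubes of ideals, which goes back to Eisenstein (see \cite{bhargava}).

\begin{lem}\label{classLem}
For $n\ge1$ and $d\ne0$, the number of classes of cubic forms with $n\mid Q$ and $\delta=n^2d$ is $O(|nd|^\eps\Theta(d))$.
\end{lem}
\begin{proof}
Write $Q=n'Q_0$, with $Q_0$ primitive of discriminant $d_0$. Then $d=(n'/n)^2d_0$, so we may fix $n'$ and $d_0$. Let $\mathcal O$ be the quadratic ring of discriminant $d_0$, and let $\mathrm N$ denote the norm. Write $Q_0=\pm\mathrm N(s\alpha+t\beta)/\mathrm N\mathfrak a$, where $\alpha,\beta$ is a basis of an invertible ideal $\mathfrak a$.

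The form $\Phi=(G+\sqrt\delta F)/2$ satisfies $\Phi\bar\Phi=Q^3$, and it has no factor in common with $\bar\Phi$. After conjugating $\mathfrak a$ if necessary, we get $\Phi=\xi(s\alpha+t\beta)^3$ with $|\mathrm N\xi|\,\mathrm N\mathfrak a^3=n'^3$. One checks that $G_i\equiv\delta F_i\pmod2$ for each $i$. So the numbers $\xi\alpha^{3-i}\beta^i$ lie in $\Z+n'\mathcal O$. They span the $\mathcal O$-module $\xi\mathfrak a^3$, which must therefore lie in $n'\mathcal O$. Thus $\mathfrak j=\xi\mathfrak a^3/n'$ is an integral invertible ideal of norm $n'$.

Counting square roots of $d_0$ shows that there are $O(n'^\eps s(d_0))$ such ideals. Given $\mathfrak j$, the class of $\mathfrak a$ is determined up to $\mathrm{Pic}(\mathcal O)[3]$, and then $\xi$ is determined up to a unit. Rescaling $\mathfrak a$ changes $\xi$ by a cube, and there are at most three units modulo cubes. These data determine $F=(\Phi-\bar\Phi)/\sqrt\delta$ up to $\mathrm{GL}_2(\Z)$. Finally, each prime dividing the conductor of $\mathcal O$ adds $O(1)$ to the $3$-rank of the class group.
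\end{proof}

For $m=m_0$ or $m=ym_0$, we attach to $E$ the cubic form
\begin{equation}\label{cubic}
g=\left(m,\ b,\ \frac{b^2-A}{m},\ \frac{\psi(b)}{m^2}\right),\qquad g(s,1)=\frac{\psi(ms+b)}{m^2}.
\end{equation}
It is integral, by (\ref{bDiv}) and the table. It has $Q(1,0)=A$, $G(1,0)=2B$ and $\delta=-6912\Delta/m^2$. A prime of type IV divides $g_0,g_1,g_2$ but not $g_3$.

\begin{prop}\label{squareProp}
The box contains $O(X^\eps(NX^{-1/6}+N/y))$ curves.
\end{prop}
\begin{proof}
Take $m=ym_0$, so that $|\delta|=6912xe$. By Lemma \ref{classLem} and (\ref{DHeq}), there are $O(X^\eps xe)$ choices for the class of $g$. The class determines $z$ and $k_1$ in $O(X^\eps)$ ways, and there are then $O(X^\eps r/k_1)$ choices of $k$. This makes $O(X^\eps N/y)$ choices in all. For each, Lemma \ref{pointLem} with $q=m_0$ and $M\asymp ym_0$ allows $O(X^\eps(1+yX^{-1/6}))$ curves.
\end{proof}

\subsection{Dual Lattice Upper Bounds}

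Our second bound comes from counting the forms (\ref{cubic}) by Poisson summation. We first estimate the number of dual vectors. For a real cubic form $h$ and $\theta\in\R$, let $(\mu_0,\mu_1,\mu_2,\mu_3)$ be the form $h(s-\theta t,t)$. Thus
$$\mu_0=h_0,\qquad \mu_1=h_1-\theta h_0,\qquad \mu_2=h_2-2\theta h_1+\theta^2h_0 .$$

\begin{lem}\label{dualLem}
Let $\rho\le1\le T$, let $\ell$ be a positive integer, and put $K=\ell\sqrt T$. Suppose that $\rho,K,U,R$ lie between $X^{-O(1)}$ and $X^{O(1)}$, and that $K\rho^2U\le1$. Let $\mathcal G\subset\R$ be a measurable set of period $1$ such that
\begin{equation}\label{goodSet}
q^3R\,(1+|\theta-a/q|/\rho)^3\gg1
\end{equation}
for all $\theta\in\mathcal G$ and all fractions $a/q$. Let $\mathcal J$ be the integral over $\theta\in\mathcal G\cap[0,1]$ of the number of $h\in\Z^3\times\ell^{-1}\Z$ with $(h_0,h_1,h_2)\ne0$ and
\begin{equation}\label{dualBox}
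|\mu_0|\le U/\rho,\quad|\mu_1|\le U,\quad|\mu_2|\le\rho U,\quad|\mu_3|\le\rho^2U\sqrt T .
\end{equation}
Then
\begin{align}
\mathcal J&\ll X^\eps(U+U^3),\label{dual1}\\
\mathcal J&\ll X^\eps\big(U+\rho U^2+U^2\sqrt{KR}+K\rho^2U^4+K^2\rho^3U^4\big).\label{dual2}
\end{align}
\end{lem}
\begin{proof}
Since $K\rho^2U\le1$, there are $O(1)$ values of $h_3$ for given $\theta,h_0,h_1,h_2$. The vectors with $h_0=h_1=0$ contribute $O(\rho U)$. If $h_0=0\ne h_1$, the number of admissible $h_2$ has mean $2\rho U$ over $[0,1]$, so these vectors contribute $O(\rho U^2)$. Both amounts are acceptable.

From now on $h_0\ne0$. We sum over $h$ modulo the translations $s\mapsto s+nt$, and integrate over all of $\mathcal G$. Put
$$P=h_1^2-h_0h_2=\mu_1^2-\mu_0\mu_2,\qquad V=(|P|+\rho U|h_0|)^{1/2}.$$
If (\ref{dualBox}) holds, then $|\mu_1|\le V\ll U$ and $|\mu_1^2-P|\le\rho U|h_0|$. So for given $h_0,h_1,h_2$, the admissible $\theta$ have measure
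\begin{equation}\label{measure}
O(\rho U/V).
\end{equation}

The class of $h_1$ modulo $h_0$ is a square root of $P$. There are $O(X^\eps s(\gcd(P,h_0)))$ such roots, which is $O(X^\eps)$ on average over $h_0$ in a dyadic interval. By (\ref{measure}), the value $P=0$ contributes $O(X^\eps U)$, and each $P\ne0$ contributes $O(X^\eps U^2|P|^{-1/2})$. Summing over $|P|\ll U^2$ proves (\ref{dual1}). For (\ref{dual2}) we may assume that $P\ne0$ and that $V$ lies in a fixed dyadic interval. There are two cases.

\medskip\noindent\emph{Case 1: $\delta(h)\ne0$.} Since $|\mu_0|\le V^2/(\rho U)$, we have
$$\delta(h)=(\mu_1\mu_2-\mu_0\mu_3)^2-4P(\mu_2^2-\mu_1\mu_3)\ll V^2\rho^2U^2T .$$
Fix the denominator $n\mid\ell$ of $h_3$. The form $nh$ is integral, and its covariant $Q$ is divisible by $n$. Its discriminant is $n^2d$, where $0<|d|\ll Z=(KV\rho U)^2$. By Lemma \ref{classLem}, for each $d$ it lies in one of $O(X^\eps\Theta(d))$ classes.

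Let $F$ represent such a class. Then $nh=F\circ\gamma$ with $\gamma\in\mathrm{SL}_2(\Z)$, and the first column $u$ of $\gamma$ determines $h$ up to translation. Modulo $n$, the form $nh$ is a unit times $t^3$. So $F$ is a unit times the cube of a linear form modulo $n$, and $u$ lies in the kernel of that linear form. This is a lattice of index $n$ depending only on $F$. Also $|Q_F(u)|=n^2|P|\ll n^2V^2$. Within a disc of radius $X^{O(1)}$, this inequality defines a region of area $O(X^\eps nV^2|d|^{-1/2})$. Lemma \ref{starLem} leaves $O(X^\eps(1+V^2|d|^{-1/2}))$ vectors $u$. By (\ref{DHeq}) and (\ref{measure}), this case contributes
$$\ll X^\eps\frac{\rho U}{V}\big(Z+V^2\sqrt Z\big)\ll X^\eps(K^2\rho^3U^4+K\rho^2U^4).$$

\medskip\noindent\emph{Case 2: $\delta(h)=0$.} Now $h$ has a rational double root. So for some reduced fraction $a/q$,
$$h_i=\alpha(a/q)^i+i\beta(a/q)^{i-1},\qquad \mu_i=\alpha\eta^i+i\beta\eta^{i-1},\qquad \eta=a/q-\theta .$$
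Here $\alpha=h_0$ and $\beta^2=P$, so $\alpha$ and $\beta$ are nonzero integers. Translation lets us take $a$ modulo $q$. The conditions $h_1,h_2,\ell h_3\in\Z$ say that
$$\alpha=q\alpha',\qquad q\mid\alpha'a+2\beta,\qquad q^2\mid\ell(\alpha'a+3\beta)$$
for an integer $\alpha'$. Write $q=q_0q_1$ with $q_0=\gcd(q,\ell)$. Then $q_1^2\mid\alpha'a+3\beta$. It follows that $\beta=q_1\beta'$ and $\alpha'=q_1\alpha''$, with
$$\alpha''a\equiv-2\beta'\pmod{q_0},\qquad \alpha''a\equiv-3\beta'\pmod{q_1}.$$
These congruences have at most $\gcd(q_0,q_1)\gcd(\alpha'',q)$ solutions $a$ modulo $q$. Hence, for given $q$, the number of $(\alpha,\beta,a)$ with $|\alpha|\le L_1$ and $|\beta|\le L_2$ is
\begin{equation}\label{degCount}
\ll X^\eps L_1L_2\frac{\gcd(q_0,q_1)}{q\,q_1^2}.
\end{equation}

Fix a dyadic interval for $W=1+|\eta|/\rho$. We claim that
$$|\beta|\ll V,\qquad |\alpha|\ll \frac{V}{\rho W},\qquad V\ll \frac{U\sqrt T}{W}.$$
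The first bound is clear. If $|\eta|\le\rho$, the others follow from $\rho U|\alpha|\le V^2$ and $V\ll U$. If $|\eta|>\rho$, the second follows from $\alpha\eta=\mu_1-\beta$. The third then follows from (\ref{dualBox}), the definition of $V$, and the identities
$$\beta=\mu_3/\eta^2-\mu_2/\eta,\qquad \alpha\eta=3\mu_2/\eta-2\mu_3/\eta^2 .$$
Combining the third bound with $V\ll U$ gives $V\ll UT^{1/4}W^{-1/2}$. By (\ref{goodSet}), $W^{-3/2}\ll q^{3/2}\sqrt R$. So by (\ref{measure}) and (\ref{degCount}), each $q$ contributes
$$\ll X^\eps\frac{UV}{W}\,\frac{\gcd(q_0,q_1)}{q\,q_1^2}\ll X^\eps U^2T^{1/4}\sqrt{Rq_0}\ \frac{\gcd(q_0,q_1)}{q_1^{3/2}} .$$
The sum over $q_0\mid\ell$ and $q_1\ge1$ is $O(X^\eps U^2\sqrt{KR})$.
\end{proof}

\begin{prop}\label{dualProp}
Suppose that $y\le X^{1/6}$. The number of curves in the box with no rational point of order $2$ is
$$O\big(X^\eps(NX^{-1/6}+X^{5/12}+X^{5/6}z/N)\big).$$
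\end{prop}
\begin{proof}
Fix $z$, $k$ and the product $e_1$ of the primes of type IV. There are $O(X^\eps zr)$ ways to do so. Write $e=e_0e_1$. We run the argument twice: once with $m=ym_0$ and $Y$ the left end of the interval for $y$, and once with $m=m_0$ and $Y=1$. Put
$$K=\ell\sqrt T,\qquad\rho=\frac{X^{1/6}}{YeK},\qquad U=\frac{e}{\rho X^{1/6}},$$
$$(R_0,R_1,R_2,R_3)=(\rho^2X^{1/6},\ \rho X^{1/6},\ X^{1/6},\ Ym_0).$$

By (\ref{bDiv}) and the table, the polynomial $g(s)=\psi(ms+b)/m^2$ lies in the lattice
$$\Lambda=\Big\{\sum_{i=0}^3 a_is^i\in\Z[s]:\ m_0\mid a_3,\ e_1\mid a_2,\ e\mid a_1,\ e_0\mid a_0\Big\}.$$
This lattice has covolume $m_0e^2$ and is stable under $s\mapsto s+e_0$. Different curves give polynomials which are not translates of each other.

Let $\mathcal B_\theta$ be the set of real polynomials of degree at most $3$ whose $i$-th Taylor coefficient at $\theta$ is at most $CR_i$ in absolute value, where $C$ is a large constant. Let $\tau$ be the real cube root of $B$. Then
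$$\tau^2-A=\frac{B^2-A^3}{\tau^4+\tau^2A+A^2}\ll\frac{X^{1/3}}T,\qquad\psi(\tau)=3\tau(\tau^2-A).$$
For $|\zeta-\tau|\le X^{1/6}/\sqrt T$ we therefore have $\psi(\zeta)\ll X^{1/2}/T$, $\psi'(\zeta)\ll X^{1/3}/\sqrt T$ and $\psi''(\zeta)\ll X^{1/6}$. So $g\in\mathcal B_\theta$ for all $\theta$ in an interval of length $\rho$.

Since $g$ has no rational root, $|g(a/q)|\ge q^{-3}$ for every fraction $a/q$. Expanding $g$ about $\theta$ shows that each of these $\theta$ satisfies (\ref{goodSet}) with $R=R_0$. Let $\mathcal G$ be the set defined by that inequality. The number of our curves is then at most
$$\frac1\rho\int_{\mathcal G\cap[0,e_0]}|\Lambda\cap\mathcal B_\theta|\,d\theta .$$

Majorize $\mathcal B_\theta$ by a nonnegative function whose Fourier transform is supported in the dual box, and apply Poisson summation. This bounds $|\Lambda\cap\mathcal B_\theta|$ by $O(R_0R_1R_2R_3/(m_0e^2))$ times the number of functionals $\phi$ in the dual lattice with $|\phi((s-\theta)^i)|\le1/R_i$ for all $i$. Put $h_i=e\phi(s^i)$. Then $h\in\Z^3\times\ell^{-1}\Z$ and $e_0\mid h_2$, and the inequalities are exactly (\ref{dualBox}). Note that $K\rho^2U=1/Y\le1$. So the number of curves is
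$$\ll \mathcal P\,\mathcal I,\qquad \mathcal P=\frac{YX^{1/2}\rho^2}{e^2},$$
where $\mathcal I$ is the integral over $\mathcal G\cap[0,e_0]$ of the number of such $h$.

The vectors with $h_0=h_1=h_2=0$ contribute $O(e)$ to $\mathcal I$. If $\rho>1$ there are no others, because $\rho U=eX^{-1/6}<1$. Suppose that $\rho\le1$, and move $\theta$ into $[0,1]$ by translating $h$. Each $h\in\Z^3\times\ell^{-1}\Z$ then occurs once for each root modulo $e_0$ of $h_0n^2+2h_1n+h_2$. There are $O(X^\eps d)$ roots, where $d=\gcd(h_0,h_1,h_2,e_0)$. Apply Lemma \ref{dualLem} to $h/d$, with $(U,\ell)$ replaced by $(U/d,d\ell)$. This substitution reduces every term in (\ref{dual1}) and (\ref{dual2}) by a factor of at least $d$. Hence both of these bounds hold for $\mathcal I$ once $e$ is added to them.

Take first $Y=y$, and use (\ref{dual2}). We have
\begin{align*}
\mathcal Pe&=\frac{X^{5/6}}{Ye^3K^2},&\mathcal PU&=\frac{X^{1/2}}{e^2K},&\mathcal P\rho U^2&=\frac{X^{1/3}}{eK},\\
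\mathcal PU^2\sqrt{KR_0}&=\frac{X^{5/12}}{e\sqrt K},&\mathcal PK\rho^2U^4&=\frac{Ye^2K}{X^{1/6}},&\mathcal PK^2\rho^3U^4&=eK .
\end{align*}
The third term is at most the fourth. Since $Y\le X^{1/6}$, the second is at most the geometric mean of the first and the fourth, with weights $1/3$ and $2/3$. It remains to multiply by $zr$. By (\ref{kIneq}) and $e^3K^2=z^3kT$,
$$\frac{zr}{e^3K^2}\asymp\frac{yN}{X},\qquad zr\le e\sqrt K,\qquad zre^2K\le\frac{z^3kT}{r}\asymp\frac{Xz}{yN}.$$
As $e\ge z$, the total number of curves is
\begin{equation}\label{first}
\ll X^\eps\left(\frac{N}{X^{1/6}}+X^{5/12}+\frac{X^{5/6}z}{N}+\frac{X}{yN}\right).
\end{equation}

Now take $Y=1$, and use (\ref{dual1}). Here $U\le e+U^3$ and $\mathcal PU^3=e^2KX^{-1/6}$, so the total is
\begin{equation}\label{second}
\ll X^\eps\left(\frac{yN}{X^{1/6}}+\frac{X^{5/6}z}{yN}\right).
\end{equation}
The Proposition follows from (\ref{first}) if $yN\ge X^{7/12}$, and from (\ref{second}) otherwise.
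\end{proof}

The curves that we have left out can be counted directly.

\begin{lem}\label{torsionLem}
The box contains $O(X^{1/6+\eps}yr)$ curves with a rational point of order $2$.
\end{lem}
\begin{proof}
Let $\zeta\ll X^{1/6}$ be an integer root of $\psi$, and let $n=3(\zeta^2-A)$. The pair $(\zeta,n)$ determines $E$, and $108(A^3-B^2)=n^2(9A-n)$. Let $p\ge5$ divide $n$. If $p$ is multiplicative, then $v_p(\Delta)$ is even, so $p\mid yk$. If $p$ is additive, it has type III, because $\psi$ is irreducible over $\Q_p$ for types II and IV. Hence $\rad(n)\ll yr$, which leaves $O(X^\eps yr)$ values of $n$.
\end{proof}

\section{Values of Quartic Forms}\label{quarticSec}

Proposition \ref{dualProp} is weak when $N/z$ is small. In that case $\Delta$ is nearly a cube. With $m=zj_3$, we attach to $E$ the quartic form
\begin{equation}\label{quartic}
f=\left(m,\ b,\ \frac{b^2-A}{m},\ \frac{\psi(b)}{m^2},\ \frac{b^4-6Ab^2+8Bb-3A^2}{m^3}\right).
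\end{equation}
Equivalently, $m^3f(s,1)=\zeta^4-6A\zeta^2+8B\zeta-3A^2$ with $\zeta=ms+b$. This form is integral, by (\ref{bDiv}) and the table. It has $Q(1,0)=A$, $G(1,0)=2B$, $I=0$ and
$$J=6912\Delta/m^3=\pm6912\,(xj_1)(yj_2)^2 .$$
The content of $f$ is bounded. Indeed, its square divides $A$ and its cube divides $J$, and $f_0$ or $f_3$ is a unit at every additive $p\ge5$.

Quartic forms with $I=0$ have been counted by the size of $J$ (see \cite{ABS}). We need a bound that gains from the square factor of $J$.

\begin{lem}\label{quarticLem}
Let $Z=xj_1$ and $W=yj_2$. The forms (\ref{quartic}) attached to the curves of the box lie in $O(X^\eps(ZW+(ZW^2)^{2/3}))$ classes.
\end{lem}
\begin{proof}
Suppose first that $f$ has a rational root. At a prime of type III, every root $\zeta$ has valuation $1/2$. So there is no such prime, and $J$ is cubefree up to a bounded factor. Choose a representative with $f_0=0$. Then
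$$4f_1f_3=3f_2^2,\qquad J=f_2^3/2-f_1^2f_4,$$
and in particular $f_1\neq0$. These equations give $v_p(J)\ge\frac32v_p(f_1)$ for $p\ge5$, and the same up to $O(1)$ for $p=2,3$. So up to a bounded factor, $f_1$ is a squarefree divisor of $J$. By translating we may reduce $f_2$ modulo $2f_1$, and since $f_1\mid3f_2^2$ this leaves $O(1)$ values of $f_2$. Then $f_3$ and $f_4$ are determined. As $J$ takes $O(ZW)$ values, we get $O(X^\eps ZW)$ classes.

Now suppose that $f$ has no rational root. Identify integral cubics with $\Z^4$, and define $\omega\in\bigwedge^2\Z^4$ by
$$(\omega_{01},\omega_{02},\omega_{03},\omega_{12},\omega_{13},\omega_{23})=(f_0,\,2f_1,\,3f_2,\,f_2,\,2f_3,\,f_4).$$
The Pl\"ucker relation for $\omega$ is the equation $I=0$. So $\omega=g\wedge g'$ for two cubics $g,g'$, and expanding gives
$$9f=\frac{\partial g}{\partial s}\frac{\partial g'}{\partial t}-\frac{\partial g}{\partial t}\frac{\partial g'}{\partial s},\qquad\langle g,g'\rangle:=\omega_{03}-3\omega_{12}=0 .$$
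The pairing $\langle\, ,\rangle$ is $\mathrm{SL}_2$-invariant, so the map $f\mapsto\omega$ is equivariant. Let $\Pi$ be the lattice of integral cubics in the plane of $\omega$. A double root of a nonzero member of $\Pi$ would be a rational root of $f$, so all these members have $\delta\ne0$.

Let $w\asymp W$ be the part of $yj_2$ prime to $6$, and let $p\mid w$. By (\ref{bDiv}) and the table, $p\mid f_2$, $p^2\mid f_3$ and $p^2\mid f_4$, while $f_0$ or $f_1$ is a unit. Three rows of the antisymmetric matrix $\omega$ are
$$(0,f_0,2f_1,3f_2),\qquad(-f_0,0,f_2,2f_3),\qquad(-2f_1,-f_2,0,f_4).$$
The first row and one of the other two form a basis of $\Pi\otimes\Z_p$. Multiplying the first row by $p$ gives a sublattice of index $p$, all of whose members satisfy $p\mid g_1$, $p\mid g_2$ and $p^2\mid g_3$. For such $g$ we have $p\mid Q_g$ and $p^3\mid\delta(g)$. Doing this for every $p\mid w$ gives a sublattice $\Pi_w$ of index $w$.

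Put $L=(ZW^2)^{1/3}\asymp|J|^{1/3}$. In the real coordinates where $f$ is a multiple of a fixed form, $\Pi$ has covolume $O(L)$. By Minkowski's theorem, $\Pi_w$ contains a nonzero vector of length $O(\sqrt{wL})$. Write it as $ng$ with $g$ primitive, and write $w=w_1w_2$ with $w_2=\gcd(n,w)$. Then $\delta(g)\ll(wL/w_2^2)^2$, and $g$ satisfies the congruences above at every $p\mid w_1$. Therefore
$$w_1\mid Q_g,\qquad\delta(g)=w_1^2d,\qquad w_1\mid d,\qquad0<|d|\ll L^2/w_2^2 .$$
Fix dyadic intervals for $w_1$ and $|d|$. By Lemma \ref{classLem}, (\ref{DHeq}) and the divisor bound, there are $O(X^\eps|d|)$ possibilities for $w_1$ together with the class of $g$.

Fix a representative $g$ of such a class. The class of $f$ is determined by a vector $\omega$ in the rank two lattice
$$\Gamma=\{g\wedge g':g'\in\Z^4,\ \langle g,g'\rangle=0\},$$
and $\omega$ is a bounded multiple of a primitive vector. Pass to the real coordinates where $g=\lambda g^0$, with $g^0$ fixed and $\lambda\asymp|\delta(g)|^{1/4}$. The kernel of $\langle g,\cdot\rangle$ in $\Z^4$ has covolume $\asymp\lambda$. Its quotient by $\Z g$ has covolume $\asymp1$, so $\Gamma$ has covolume $\asymp\lambda^2\asymp w_1|d|^{1/2}$.

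On the plane of $\Gamma$, the invariant $J$ is a fixed binary cubic form with distinct roots. It suffices to check this over $\mathbb C$, where $g^0=(1,0,0,1)$ and $g'=(0,\beta,\gamma,0)$ give $J=(\gamma^3-\beta^3)/4$. So the region $|J|\ll L^3$ has area $O(L^2)$. By Lemma \ref{starLem}, the number of classes of $f$ is
$$\ll X^\eps|d|\left(1+\frac{L^2}{w_1|d|^{1/2}}\right)\ll X^\eps\left(L^2+\frac{L^3}{W}\right),$$
as claimed.
\end{proof}

\begin{prop}\label{cubeProp}
If $N/y\ge X^{1/3}$, the box contains $O(X^\eps(NX^{-1/6}+N/z))$ curves.
\end{prop}
\begin{proof}
By (\ref{kIneq}), $y^3\le N^3/X\ll x^2yr^3/k\ll x^2y/j_2^2$. So $W\ll Z$ in Lemma \ref{quarticLem}, and there are $O(X^\eps xyj_1j_2)$ classes. The class determines $j_1$ and $j_2$ in $O(X^\eps)$ ways, and there are then $O(X^\eps r/(j_1j_2))$ choices of $k$. This makes $O(X^\eps N/z)$ choices in all. For each, Lemma \ref{pointLem} with $q=j_3$ and $M\asymp zj_3$ allows $O(X^\eps(1+zX^{-1/6}))$ curves.
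\end{proof}

The last terms of Propositions \ref{dualProp} and \ref{cubeProp} have product $X^{5/6}$, and this gives our upper bound.

\begin{proof}[Proof of Theorem \ref{upperThm}]
It is enough to show that each box contains $O(X^\eps(NX^{-1/6}+X^{5/12}))$ curves, where $N=xyzr$. Proposition \ref{squareProp} gives this if $y\ge X^{1/6}$ or $N/y\le X^{5/12}$. Assume that neither holds. Then Proposition \ref{cubeProp} applies, and gives the result if $N/z\le X^{5/12}$.

If $N/z>X^{5/12}$, Proposition \ref{dualProp} handles the curves with no rational point of order $2$. For the others, note that
$$y^2r^3\ll \frac{y^2z^2k}{r}\ll \frac{Xy}{N}<X^{7/12}.$$
Since $y<X^{1/6}$, we get $yr\ll X^{1/4}$, and Lemma \ref{torsionLem} gives $O(X^{5/12+\eps})$.
\end{proof}

\section{Ordering by Conductor}\label{condSec}

Let $S^*(X,N)$ be the number of all elliptic curves with $X/2<H(E)\le X$ and $N_E\le N$.

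\begin{lem}\label{twistLem}
We have $S^*(X,N)\ll X^{5/6+\eps}(N/X)^{6/7}+X^{5/12+\eps}$ for $N\le X$.
\end{lem}
\begin{proof}
A curve with $c_4c_6=0$ is additive at every bad prime $p\ge5$, and its bad primes determine it in $O(N^\eps)$ ways. There are $O(N^{1/2+\eps})$ of these curves, which is acceptable.

Write any other $E$ as the twist of a twist-minimal $E_0$ by a squarefree integer. Let $d=d_0d_1d_2$ be the part of this integer prime to $6$, where $E_0$ is good at $d_0$, multiplicative at $d_1$ and additive at $d_2$. Then $H(E)\asymp d^6H(E_0)$ and $N_E\asymp d_0^2d_1N_{E_0}$. Fix dyadic intervals for the $d_i$. As $d_1d_2\mid N_{E_0}$, Theorem \ref{upperThm} bounds the number of $E$ by
$$\ll X^\eps d_0\left(\frac{N}{d_0^2d_1}\,\frac{d}{X^{1/6}}+\frac{X^{5/12}}{d^{5/2}}\right)\ll X^\eps\big(d_2NX^{-1/6}+X^{5/12}\big).$$
Since $d_2^3\mid c_4$ and $d_2^4\mid c_6$, this number is also $O(X^{5/6}d_2^{-6})$. Take the geometric mean of the two bounds, with weights $6/7$ and $1/7$, when the term $d_2NX^{-1/6}$ dominates.
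\end{proof}

The rest of the argument is a standard sieve. Write $\iota=|\Delta|/N_E$. Every curve has a unique minimal Weierstrass equation with $a_1,a_3\in\{0,1\}$ and $a_2\in\{-1,0,1\}$. Call equations of this shape reduced. For each of the $12$ choices of $(a_1,a_2,a_3)$, the pair $(c_4,c_6)$ runs over a coset of a lattice of covolume $48\cdot864$. So reduced equations have density $1/3456$ in the plane. Every integral equation is a translate of exactly one reduced equation, so translation-invariant congruence conditions hold for reduced equations with their Haar densities.

By Tate's algorithm, whether an equation is minimal with $v_p(\iota)=j$ depends only on its coefficients modulo $p^{O(j+1)}$. Cremona and Sadek \cite[Section 2]{CS} show that for every $p$, and $n\geq 1$, minimal equations of type $\mathrm I_n$ and $\mathrm I_n^*$ have densities $(p-1)^2p^{-n-2}$ and $(p-1)^2p^{-n-7}$. Types III, IV, $\mathrm I_0^*$, $\mathrm{IV}^*$, $\mathrm{III}^*$, $\mathrm{II}^*$ have densities $(p-1)p^{-i}$ with $i=4,5,6,8,9,10$. Hence $\sigma_p(j)\ll p^{-j-1}$ for $j\ge1$. Putting $\sigma(n)=\prod_{p\mid n}\sigma_p(v_p(n))$, we get
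\begin{equation}\label{converge}
\sum_n\sigma(n)n^{9/10}<\infty .
\end{equation}
In particular the product defining $c$ converges.

The region where $H\asymp X$ and $|\Delta|\le D$ has area $O(X^{5/6}\min(1,D/X))$. By counting in residue classes, the number of curves in this region with $\iota=n$ is
\begin{equation}\label{smallIndex}
\ll\sigma(n)X^{5/6}\min(1,D/X)+n^{O(1)}X^{1/2}.
\end{equation}
Fix a small $\eta>0$ such that the last term, summed over $n\le X^\eta$, is $O(X^{5/6-\eta/2})$. By Lemma \ref{twistLem}, the number of curves with $H\le X$ and $\iota>X^\eta$ is also $O(X^{5/6-\eta/2})$.

\begin{lem}\label{tailLem}
For each $\kappa<2$ there is a $\gamma>0$ such that $S^*(X,N)\ll N^{5/6}(N/X)^\gamma$ whenever $N\le X\le2N^\kappa$.
\end{lem}
\begin{proof}
If $X\ge N^{1+\eta/2}$, this follows from Lemma \ref{twistLem}, since $6/7>5/6$ and $5\kappa/12<5/6$. Otherwise, sum (\ref{smallIndex}) with $D=nN$ over $n\le X^\eta$. By (\ref{converge}),
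$$S^*(X,N)\ll X^{5/6}(N/X)^{9/10}+X^{5/6-\eta/2}\ll N^{5/6}(N/X)^{1/15}+N^{5/6-\eta/12}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{condThm}]
Fix $R\ge1$ and $n$, and let $X=RN$. We count the curves with $H\le X$, $\iota=n$ and $|\Delta|\le nN$. Impose minimality and $v_p(\iota)=v_p(n)$ for all $p\le Z$, where $Z\ge n$ is fixed. An equation that meets these conditions but fails at a larger prime $p$ has $p^2\mid\Delta$. The primes $Z<p\le X^\eta$, together with the non-minimal equations, account for $O(X^{5/6}/Z)+o(X^{5/6})$ such equations, by direct counting. The remaining ones have $\iota>X^\eta$, and there are $o(X^{5/6})$ of them. Letting $Z\to\infty$, our count is
$$\left(\frac{\mathrm{Area}\{H\le R,\ |\Delta|\le n\}}{3456}\prod_p\sigma_p(v_p(n))+o(1)\right)N^{5/6}.$$
By (\ref{converge}), (\ref{smallIndex}) and the bound for $\iota>X^\eta$, we may sum this over $n$. So the number of curves with $N_E\le N$ and $H\le RN$ is asymptotic to $c(R)N^{5/6}$, where $c(R)$ increases to $c$ as $R\to\infty$.

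Those with $H>N_E^\kappa$ have $N_E<(RN)^{1/\kappa}$, and by Lemma \ref{twistLem} there are $o(N^{5/6})$ of them. By Lemma \ref{tailLem}, there are $O(R^{-\gamma}N^{5/6})$ curves with $N_E\le N$ and $RN<H\le N^\kappa$. Letting $R\to\infty$ proves the asymptotic formula.

Bhargava and Shankar \cite{BS} proved that the $2$-Selmer group has average size $3$ when curves are ordered by height. So the sum of $2^{\mathrm{rank}}$ over the curves with $H\le X$ is $O(X^{5/6})$. This deals with $H\le N$. For $2^{j-1}N<H\le2^jN$, use the inequality $\mathrm{rank}\le2j+2^{\mathrm{rank}-2j}$. By Lemma \ref{tailLem}, the ranks of our curves in this range have sum $O((j2^{-\gamma j}+2^{-j})N^{5/6})$. The sum over $j\ge1$ is $O(N^{5/6})$.
\end{proof}

\section{Conclusion}

We have proved Conjecture \ref{mainConj} for $\nu\ge7/12$, and the asymptotic formula by conductor for $\kappa<2$. Both conjectures remain open in full. Even assuming Conjecture \ref{szpiro}, the second would require some $\kappa>6$. We have also not widened Kane's range for Mazur's original question.

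The exponent $5/12$ is the limit of our three bounds. Take $x=X^{1/4}$, $y=z=r=X^{1/12}$ and $k=r^4$, so that $N=X^{1/2}$. We expect about $X^{1/3}$ such curves, while each of Propositions \ref{squareProp}, \ref{dualProp} and \ref{cubeProp} gives $X^{5/12}=N^{5/6}$. To pass $\kappa=2$ by these methods, one would have to show that most of the forms counted represent no curve in the box, or find cancellation among the dual vectors.

\end{document}
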